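\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=1.2in,vmargin=1in]{geometry}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\len}{len}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\A{\mathcal{A}}
\newcommand\B{\mathcal{B}}
\newcommand\cE{\mathcal{E}}
\newcommand\cH{\mathcal{H}}
\newcommand\cN{\mathcal{N}}
\newcommand\OO{\mathrm{O}}
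\newcommand\tpi{\widetilde{\pi}}
\renewcommand{\phi}{\varphi}

\title{Sharp vanishing ranges for the twisted cohomology of $\SL_n\Z$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For all $n\ge i+2$, we determine the least size $\|\lambda\|$ of a rational representation $V_\lambda$ such that $\HH^{\binom n2-i}(\SL_n\Z;V_\lambda)\neq0$. In codimension one the answer is $n^2-5n+8$ for $n\ge4$, where Church--Putman had proved the lower bound $n-2$. We also give a sharp vanishing range that depends only on $i$ and the number of distinct entries of $\lambda$. Both results come from a factorization of the space of automorphic forms of level one.
\end{abstract}

\section{Introduction}

By a theorem of Borel--Serre \cite{BS}, the cohomology of $\SL_n\Z$ with coefficients in a rational vector space is zero above degree $\binom n2$. We say that degree $\binom n2-i$ has \emph{codimension $i$}. Church--Farb--Putman \cite{CFP1} conjectured that with coefficients in $\Q$, the cohomology also vanishes in codimension $i$ once $n\ge i+2$. The cases $i=0,1,2$ are due to Lee--Szczarba \cite{LS}, Church--Putman \cite{CP}, and Br\"uck--Miller--Patzt--Sroka--Wilson \cite{BMPSW}. Deng \cite{Deng} recently proved the whole conjecture.

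Less is known for twisted coefficients. Write $V_\lambda$ for the irreducible rational representation of $\GL_n\Q$ with highest weight $\lambda_1\ge\dots\ge\lambda_n$, and put $\|\lambda\|=\sum_j(\lambda_j-\lambda_n)$. Vanishing in codimension $i$ for
\begin{equation}\label{eq:old}
n\ge i+2+\|\lambda\|
\end{equation}
was proved for $i=0$ in \cite{CFP2}, and for $i=1$ it is the main theorem of \cite{CP}. Deng's estimates are specific to trivial coefficients \cite[\S1.6]{Deng}. For computations with $n=3$ and $n=4$, see \cite{BHHM,Horozov}.

Our first theorem gives the best possible bound on $\|\lambda\|$ for every $n$ and every $i\le n-2$. Define
\[
\mu(n,i)=\begin{cases}
(n-2i)(n-2i-1)+2i^2&\text{if }n\ge4i,\\[2pt]
\big\lceil\tfrac23(n-i)(n-i-1)\big\rceil+\delta(4i-n)&\text{if }n<4i,
\end{cases}
\]
where $\delta$ is zero apart from the following seven values:
\[
\begin{array}{c|ccccccc}
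j&1&3&4&5&6&11&12\\\hline
\delta(j)&-1&1&2&4&2&2&2
\end{array}
\]

\begin{maintheorem}[{\bf Optimal Vanishing Theorem}]\label{thm:A}
Let $0\le i\le n-2$. Then
\[
\HH^{\binom n2-i}(\SL_n\Z;V_\lambda)=\HH^{\binom n2-i}(\GL_n\Z;V_\lambda)=0\qquad\text{whenever }\|\lambda\|<\mu(n,i).
\]
Both groups are nonzero for some $\lambda$ with $\|\lambda\|=\mu(n,i)$.
\end{maintheorem}

\begin{remark}
For $i=1$ and $n\ge4$, the range $\|\lambda\|\le n-3$ of \cite{CP} becomes $\|\lambda\|\le n^2-5n+7$. For $i=0$, the range $\|\lambda\|\le n-2$ of \cite{CFP2} becomes $\|\lambda\|<n(n-1)$.
\end{remark}

\paragraph{Large weights.}
Vanishing also holds for many weights of arbitrarily large size. Define
\[
\psi(\lambda)=\sum_{j=1}^{n-1}\min(\lambda_j-\lambda_{j+1},\,4).
\]

\begin{maintheorem}[{\bf Uniform Vanishing Theorem}]\label{thm:B}
For every $\lambda$ and every $i\ge0$,
\[
\HH^{\binom n2-i}(\SL_n\Z;V_\lambda)=\HH^{\binom n2-i}(\GL_n\Z;V_\lambda)=0\qquad\text{whenever }n\ge i+2+\psi(\lambda).
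\]
Conversely, every finite sequence with terms in $\{1,21\}$ is the sequence of nonzero differences $\lambda_j-\lambda_{j+1}$ of a weight for which both groups are nonzero with $n=i+1+\psi(\lambda)$.
\end{maintheorem}

\begin{remark}
Since $\psi(\lambda)\le\|\lambda\|$, this contains \eqref{eq:old} for all $i$, and the case $\lambda=0$ is Deng's theorem. If $\lambda$ has $s+1$ distinct entries, we get vanishing for $n\ge i+2+4s$, and this is sharp for every $s$. For instance, all symmetric powers of $\Q^n$ have vanishing cohomology in codimension $i$ once $n\ge i+6$.
\end{remark}

\paragraph{The proofs.}
Franke \cite{F98} showed that the cohomology can be computed from automorphic forms. These decompose according to their cuspidal support, and a support is a union of segments $\{\sigma,\sigma|\det|,\dots,\sigma|\det|^{k-1}\}$. We show that the forms with a given support are parabolically induced from its segments, up to corrections caused by vanishing central $L$-values. We then bound the cohomology of each segment. This gives an inequality for the cohomological degree in terms of a partition of $\lambda+\rho$. Cusp forms of level one have large weight, and a counting argument uses this to show that the least $\|\lambda\|$ is attained by a support consisting of characters.

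\paragraph{Relation to earlier work.}
The closest work is Deng's \cite{Deng}, and we follow its general plan: combine Franke's filtration with the weight bounds of Chenevier--Lannes \cite{CL}, and use constant terms to separate a support into parts. Those weight bounds were applied to $\SL_n\Z$ earlier by Grbac--Grobner \cite{GG}. Deng separates groups of cuspidal factors whose exponents lie in disjoint intervals, and treats three remaining patterns individually. Our Proposition~\ref{prop:factor} also separates segments whose exponents overlap. The intertwining operators that it uses are those studied by Harder--Raghuram \cite{HR}. The estimates of \S\ref{sec:clusters}, which allow $\lambda+\rho$ to have gaps, are the other main new ingredient.

The cohomology of a segment of characters was computed by Franke \cite{F08}; see \cite{AMP,BCGP} for related constructions of classes. The disappearance of top-degree residual classes goes back to Rohlfs--Speh \cite{RS}. We prove the versions of these two facts that we need, and we use no theorem from \cite{Deng}.

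\paragraph{Outline.}
We prove the factorization in \S\ref{sec:forms} and the degree inequality in \S\ref{sec:degree}. In \S\ref{sec:vanishing} we deduce Theorems~\ref{thm:A} and~\ref{thm:B} from a combinatorial estimate, whose proof is postponed to \S\ref{sec:clusters}.

\section{A factorization of the space of automorphic forms}\label{sec:forms}

We begin in \S\ref{sec:induced} with the cohomology of induced modules. We recall the required results on automorphic forms in \S\ref{sec:levelone}, and prove the factorization in \S\ref{sec:factor}.

Shapiro's lemma gives $\HH^*(\SL_n\Z;V)=\HH^*(\GL_n\Z;V)\oplus\HH^*(\GL_n\Z;V\otimes\det)$. Twisting by $\det$ changes neither $\|\lambda\|$ nor $\psi(\lambda)$, so it suffices to treat $\GL_n\Z$. We extend scalars to $\C$ throughout.

\subsection{The cohomology of induced modules}\label{sec:induced}

Put $\nu=|\det|$. A \emph{module} is a $(\mathfrak{gl}_m,\OO(m))$-module, and $\times$ denotes normalized induction from a block upper triangular subgroup. A \emph{parameter} is a set of $m$ real numbers with integer differences, regarded as a (generalized) infinitesimal character. The parameter of $V_\lambda$ is
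\[
A=\{\lambda_j+\tfrac{n+1}2-j : 1\le j\le n\}.
\]
A \emph{coefficient module} is an irreducible rational representation twisted by a real power of $\nu$. If a module $X$ and a coefficient module $F$ have the same parameter, set
\[
\cH^r(X;F)=\HH^{\binom m2-m+r}(\mathfrak{gl}_m,\OO(m);X\otimes F^*).
\]
We call $r$ the \emph{excess}, so codimension $i$ corresponds to excess $m-i$. We omit $F$ when it is understood or irrelevant. A one-dimensional $F$ has \emph{sign $+$} if $F|_{\OO(m)}=\det^{m+1}$, and \emph{sign $-$} otherwise.

For disjoint finite sets $B,B'\subset\R$, put
\[
\inv(B,B')=\#\{(x,y)\in B\times B':x<y\},\qquad \iota(B,B')=\min\big(\inv(B,B'),\inv(B',B)\big).
\]
If $B$ and $B'$ are symmetric about $s$ and $s'$, then the differences $x-y$ are symmetric about $s-s'$. Hence $\inv(B,B')=\iota(B,B')$ when $s\ge s'$.

\begin{lemma}\label{lem:induced}
Suppose that the parameters $B_1,\dots,B_p$ of $X_1,\dots,X_p$ partition the parameter of $F$. There are coefficient modules $F_j$, depending only on $F$ and the sets $B_l$, such that
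\[
\cH^r(X_1\times\dots\times X_p;F)\cong\bigoplus\ \bigotimes_j\cH^{r_j}(X_j;F_j),
\]
where the sum is over tuples with $r=\sum_j r_j-\sum_{j<l}\inv(B_j,B_l)$.

Suppose that $B_j$ consists of consecutive numbers, with all earlier sets above it and all later sets below it. If $F=V_\lambda$, and $\lambda$ takes the value $x$ at the positions of $B_j$, then $F_j$ has sign $+$ exactly when $x\equiv n-1\pmod2$. If $F$ is one-dimensional, then $F_j$ has the sign of $F$.
\end{lemma}

\begin{proof}
This is the computation of \cite[III.2.5 and III.3.3]{BW}. Let $\mathfrak n$ be the nilradical of the parabolic. By Kostant's theorem, exactly one constituent of $\HH^*(\mathfrak n;F^*)$ has the required infinitesimal character, and it lies in degree $\dim\mathfrak n-\sum_{j<l}\inv(B_j,B_l)$. Shapiro's lemma and the K\"unneth formula give the first claim.

For the second, induce in stages through the parabolic with blocks $\bigcup_{l<j}B_l$, $B_j$, $\bigcup_{l>j}B_l$. For its nilradical the relevant constituent is the top one, $(F^{\mathfrak n}\otimes\bigwedge^{\rm top}\mathfrak n)^*$. So if $k=|B_j|$, then $F_j|_{\OO(k)}=\det^{x+n-k}$. The last claim is the case of constant $\lambda$.
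\end{proof}

\subsection{Automorphic forms of level one}\label{sec:levelone}

All automorphic representations below have level one, and we identify them with their modules of $\GL_m(\widehat\Z)$-fixed vectors.

\paragraph{Cusp forms.}
Let $\sigma$ be a cuspidal representation of $\GL_d$ with parameter $A(\sigma)$. We call $d$ its \emph{rank} and the mean $s(\sigma)$ of $A(\sigma)$ its \emph{center}. Then $\sigma^0=\sigma\nu^{-s(\sigma)}$ is unitary. By Clozel's purity lemma \cite[Lemme 4.9]{Clozel}, its archimedean component is a product $D_{w_1}\times\dots\times D_{w_{\lfloor d/2\rfloor}}$, with one more factor, a character of order at most $2$, if $d$ is odd. Here $D_w$ is the discrete series of $\GL_2\R$ with parameter $\{\pm w/2\}$. Thus $A(\sigma)$ is symmetric. Its diameter $w$ is the \emph{weight} of $\sigma$.

Chenevier--Lannes \cite[Theorem F]{CL} classified these representations for $w\le22$. We use the following consequences.
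\begin{enumerate}
\item[(W1)] If $d=2$, then $w$ is odd, and $w=11$ or $w\ge15$. If moreover $L(\frac12,\sigma^0)=0$, then $w\ge17$.
\item[(W2)] If $d=3$, then $w\ge22$. If $d=4$, then $w\ge21$ or $(w_1,w_2)=(19,7)$. If $d\ge5$, then $w\ge23$.
\end{enumerate}
The second part of (W1) holds because the modular forms $\Delta$ and $\Delta E_4$ are positive on the imaginary axis.

\paragraph{Supports and segments.}
A \emph{support} is a set $\phi$ of cuspidal representations, called its \emph{factors}, whose parameters partition $A$. Let $\A(\phi)$ be the module of automorphic forms on $\GL_n\Z\backslash\GL_n\R$ with cuspidal support $\phi$. We allow polynomial dependence on $\log\nu$. Franke's comparison theorem \cite[Theorem 18]{F98} and the decomposition by cuspidal support \cite[Theorem 1.4]{FS} give
\begin{equation}\label{eq:franke}
\HH^{\binom n2-i}(\GL_n\Z;V_\lambda)\cong\bigoplus_\phi\cH^{n-i}(\A(\phi);V_\lambda).
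\end{equation}
Here we used that $g\mapsto{}^tg^{-1}$ exchanges $V_\lambda$ and $V_\lambda^*$. The factor $\C[\log\nu]$ converts $\mathfrak{gl}_n$-cohomology into the usual $\mathfrak{sl}_n$-cohomology.

A \emph{link} is a pair $\{\sigma,\sigma\nu\}\subset\phi$. A \emph{segment of type $(d,k)$} is a subset $\Sigma=\{\sigma,\sigma\nu,\dots,\sigma\nu^{k-1}\}$ of $\phi$ with $\sigma$ of rank $d$. Its parameter $A(\Sigma)$ consists of $d$ strings of $k$ consecutive numbers, and is symmetric about a center $s(\Sigma)$. We apply $\inv$ and $\iota$ to segments through their parameters. If $\Sigma$ and $\Sigma'$ are disjoint, then $\inv(\sigma,\sigma')$ is the same for all $\sigma\in\Sigma$ and $\sigma'\in\Sigma'$. So $\iota(\Sigma,\Sigma')$ is additive when the segments are subdivided.

By M\oe glin--Waldspurger \cite{MW89}, each segment supports a unique twisted discrete representation $\pi_\Sigma$, and every discrete representation arises from a segment. It is obtained from an Eisenstein series by taking a simple residue along each link. Its only nonzero cuspidal constant term embeds it in $\sigma\times\sigma\nu\times\dots\times\sigma\nu^{k-1}$. Put $\tpi_\Sigma=\pi_\Sigma\otimes\C[\log\nu]$.

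\paragraph{Eisenstein series.}
A set $S$ of links connects $\phi$ into segments, the \emph{pieces} of $S$. Fix a numbering $\Delta_1,\dots,\Delta_p$ of the pieces with weakly decreasing centers. The module $\tpi_{\Delta_1}\times\dots\times\tpi_{\Delta_p}$ consists of the derivatives at $z=0$ of flat sections of $\pi_{\Delta_1}\nu^{z_1}\times\dots\times\pi_{\Delta_p}\nu^{z_p}$. Apply the same derivative to the Eisenstein series of the section, and take the constant Laurent coefficient along a fixed generic line through $0$. This defines a linear map
\[
\Eis_S\colon\tpi_{\Delta_1}\times\dots\times\tpi_{\Delta_p}\longrightarrow\A(\phi).
\]
Let $\cE_S$ be its image. Franke's filtration theorem \cite[Theorem 14]{F98} implies that the $\cE_S$ span $\A(\phi)$. This is the only part of that theorem that we need.

For an ordering $o$ of $\phi$, let $\CT_o$ be the corresponding cuspidal component of the constant term. It is a map of modules. Let $S(o)$ be the set of links $\{\sigma,\sigma\nu\}$ for which $\sigma$ precedes $\sigma\nu$. Taking residues in the constant term formula \cite[II.1.7]{MW95} gives two facts about the Eisenstein series attached to $S$.
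\begin{enumerate}
\item[(E1)] It is killed by $\CT_o$ unless $S\subset S(o)$.
\item[(E2)] If $o$ lists the pieces one after another, each in ascending order, then its image under $\CT_o$ is given by the standard intertwining operator that reorders the pieces.
\end{enumerate}

\begin{lemma}\label{lem:cube}
We have $\A(\phi)=\bigoplus_S\cE_S$ as vector spaces. If $U$ is a family of sets of links that is closed under enlargement, then $\bigoplus_{S\in U}\cE_S$ is the common kernel of the $\CT_o$ with $S(o)\notin U$. In particular it is a submodule.
\end{lemma}

\begin{proof}
Let $o_S$ list $\Delta_1,\dots,\Delta_p$, each in ascending order. Then $S(o_S)=S$, and $\CT_{o_S}\circ\Eis_S$ is the identity by (E2). Suppose that $f=\sum f_S$ with $f_S\in\cE_S$, and that $S$ is minimal with $f_S\ne0$. By (E1), $\CT_{o_S}(f)=\CT_{o_S}(f_S)\ne0$. This shows that the sum is direct and that the common kernel lies in $\bigoplus_{S\in U}\cE_S$. The reverse inclusion is (E1).
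\end{proof}

Let $J$ and $T$ be disjoint sets of links, which we call \emph{joined} and \emph{cut}. Define $\A(\phi;J,T)$ to be the quotient of $\bigoplus_{S\supset J}\cE_S$ by the summands with $S\cap T\neq\emptyset$. For each further link $e$ there is an exact sequence of modules
\begin{equation}\label{eq:ses}
0\longrightarrow\A(\phi;J\cup\{e\},T)\longrightarrow\A(\phi;J,T)\longrightarrow\A(\phi;J,T\cup\{e\})\longrightarrow0.
\end{equation}
The same notation applies with a segment in place of $\phi$.

\subsection{The factorization}\label{sec:factor}

All $L$-functions are taken without their archimedean factors.

\begin{definition}
A factor $\tau\in\phi$ \emph{obstructs} the link $\{\sigma,\sigma\nu\}$ if $s(\tau)=s(\sigma)+\frac12$ and $L(\frac12,\sigma^0\times(\tau^0)^\vee)=0$.
\end{definition}

By complex conjugation, the condition on the $L$-value is symmetric in $\sigma$ and $\tau$. No factor of a segment obstructs a link of that same segment.

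\begin{lemma}\label{lem:nested}
Let $\Sigma$ and $\Sigma'$ be disjoint segments. Suppose that $0$ lies in the convex hull of the numbers $s(\sigma)-s(\sigma')$ with $\sigma\in\Sigma$ and $\sigma'\in\Sigma'$. Then for all such $\sigma,\sigma'$ we have
\[
|s(\sigma)-s(\sigma')|<|b-b'|\qquad\text{for all }b\in A(\sigma^0),\ b'\in A(\sigma'^0).
\]
In particular the two ranks are not both odd, and $\iota(\Sigma,\Sigma')=\frac12|A(\Sigma)|\,|A(\Sigma')|$.
\end{lemma}

\begin{proof}
The numbers $s(\sigma)-s(\sigma')$ form a progression with step $1$. Each $b'-b$ is congruent to them modulo $\Z$. It is not one of them, because the parameters are disjoint, so it lies outside their convex hull. All the claims now follow since the numbers $b'-b$ are symmetric about $0$.
\end{proof}

\begin{remark}\label{rem:obstruct}
Lemma~\ref{lem:nested} applies whenever a factor of $\Sigma'$ obstructs a link of $\Sigma$. In that case the ranks are not both $2$, since by (W1) the centers of rank-two factors differ by integers. If the ranks are $1$ and $2$, in either order, then the rank-two factors have weight at least $17$.
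\end{remark}

\begin{proposition}\label{prop:factor}
Suppose that $J\cup T$ contains every obstructed link. Let $\Sigma_1,\dots,\Sigma_p$ be the segments obtained by cutting the maximal segments of $\phi$ at $T$, in weakly decreasing order of centers. Let $J_j$ be the part of $J$ in $\Sigma_j$. Then
\[
\A(\phi;J,T)\cong\A(\Sigma_1;J_1,\emptyset)\times\dots\times\A(\Sigma_p;J_p,\emptyset).
\]
\end{proposition}

\begin{proof}
The proof has three steps.

\begin{step}
Reduction to intertwining operators.
\end{step}

Taking a constant term and projecting by cuspidal support gives a module map
\[
\A(\phi)\longrightarrow\A(\Sigma_1)\times\dots\times\A(\Sigma_p).
\]
It commutes with $\CT_o$ whenever $o$ is a concatenation of orderings of $\Sigma_1,\dots,\Sigma_p$, and for these orderings $S(o)\cap T=\emptyset$. By Lemma~\ref{lem:cube}, the target is a direct sum of subspaces indexed by the sets $S$ disjoint from $T$. By that lemma and (E1), our map sends $\cE_S$ into the summands indexed by sets containing $S$. In particular it kills $\cE_S$ if $S$ meets $T$.

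It remains to show that the diagonal entry at $S$ is bijective when $J\subset S$ and $S\cap T=\emptyset$. By (E2), this entry is induced by the intertwining operator that sorts the pieces of $S$, first by the segment $\Sigma_j$ containing them and then by decreasing center. It suffices to show that this operator is holomorphic and invertible at $z=0$ on each $\OO(n)$-type. It is a composite of operators that exchange adjacent pieces $\Delta\subset\Sigma$ and $\Delta'\subset\Sigma'$, where $\Sigma\neq\Sigma'$ are among the $\Sigma_j$ and
\begin{equation}\label{eq:swap}
s(\Delta)\ge s(\Delta'),\qquad s(\Sigma)\le s(\Sigma').
\end{equation}
Fix such a pair. By \eqref{eq:swap}, Lemma~\ref{lem:nested} applies to $\Sigma$ and $\Sigma'$. For $\sigma\in\Delta$ and $\sigma'\in\Delta'$, write $L(s)=L(s,\sigma^0\times(\sigma'^0)^\vee)$, and let $h$ be its order of vanishing at $\frac12$.

\begin{step}
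Let $s=s(\sigma)-s(\sigma')\in\frac12\Z$. The operator $\sigma\nu^z\times\sigma'\to\sigma'\times\sigma\nu^z$ is holomorphic and invertible at $z=0$, up to a scalar factor $z^{\pm h}$ when $s=\pm\frac12$.
\end{step}

Suppose that $s>0$. By the Gindikin--Karpelevich formula, the operator is $L(s+z)/L(s+z+1)$ times its archimedean component. Lemma~\ref{lem:nested} shows that $\sigma$ is not a twist of $\sigma'$. So $L$ is entire \cite[Appendice]{MW89} and has no zeros with real part at least $1$ \cite{Shahidi}. The archimedean integral converges and is nonzero, since the inducing data are tempered and $s>0$.

By Speh--Vogan \cite[Theorem 1.1]{SV}, the archimedean product can be reducible only if it has a real root, or an integral complex root whose sign on the infinitesimal character is changed by the Cartan involution. A real root would require both ranks to be odd. A complex root of this kind would give numbers $b-b'+s$ and $b-b'-s$ of opposite signs. Lemma~\ref{lem:nested} excludes both, so the archimedean operator is invertible.

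The case $s<0$ follows from the functional equation. For $s=0$ the global operator is holomorphic and unitary.

\begin{step}
The scalar factors cancel.
\end{step}

Embed $\pi_\Delta$ and $\pi_{\Delta'}$ by their constant terms. The operator exchanging them is then the restriction of the composite of the operators in Step 2 over all pairs $(\sigma,\sigma')$. This composite is $z^{hN}$ times an invertible operator, where $N$ is the number of pairs with $s=\frac12$ minus the number with $s=-\frac12$. If $hN=0$, the restriction is holomorphic and injective at $0$, hence bijective on each $\OO(n)$-type.

So suppose that $h>0$. Let $X=\{a,\dots,b\}$ and $X'=\{a',\dots,b'\}$ be the sets of centers of the factors of $\Delta$ and $\Delta'$. Writing brackets for truth values, we have
\[
N=[a-\tfrac12\in X']-[b+\tfrac12\in X']=[b'+\tfrac12\in X]-[a'-\tfrac12\in X].
\]
If $N=-1$, then $a<a'$ and $b<b'$, contrary to \eqref{eq:swap}.

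Suppose that $N=1$. A link of $\Sigma$ directly below $\Delta$ would be obstructed, because $a-\frac12\in X'$. It would then lie in $J\subset S$, which is impossible since $\Delta$ is a piece of $S$. So $\Delta$ contains the lowest factor of $\Sigma$. In the same way, $b'+\frac12\in X$ shows that $\Delta'$ contains the highest factor of $\Sigma'$. Since $a'<a$ and $b'<b$, it follows that $s(\Sigma')<s(\Sigma)$, again contrary to \eqref{eq:swap}. Hence $N=0$.
\end{proof}

\section{The degree inequality}\label{sec:degree}

In \S\ref{sec:segment} we bound the excess for a single segment. In \S\ref{sec:inequality} we combine these bounds with Proposition~\ref{prop:factor}.

\subsection{The cohomology of one segment}\label{sec:segment}

For $d\ge2$, define
\[
v_0(d,k)=dk+k-1-k\Big\lfloor\frac{(d-2)^2}4\Big\rfloor-\binom k2\binom d2 .
\]
Two factors of one segment have $\iota=\binom d2$, and we have
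\begin{equation}\label{eq:v0}
v_0(d,k)+v_0(d,k')-kk'\binom d2=v_0(d,k+k')-1.
\end{equation}
We first recall the cohomology of $\tpi_\Sigma$ for $\Sigma$ of type $(d,k)$.

\begin{itemize}
\item If $d=1$, then $\pi_\Sigma$ is a character. By Poincar\'e duality, $\cH^r(\tpi_\Sigma)$ is dual to $\HH^{2k-1-r}(\mathfrak{sl}_k,\OO(k);\C)$ for sign $+$, and to $\HH^{2k-1-r}(\mathfrak{sl}_k,\OO(k);\det)$ for sign $-$. These make up the cohomology of $\mathrm{SU}(k)/\mathrm{SO}(k)$. The first is the exterior algebra on the forms $x_{4j+1}=\operatorname{tr}(X^{4j+1})$ with $3\le2j+1\le k$. The second is zero for odd $k$. For even $k$ it is free of rank one over the first, on the Euler class in degree $k$.

\item If $d=2$, then $\pi_\Sigma$ is a Speh representation. Its $(\mathfrak{sl}_{2k},\OO(2k))$-cohomology is that of $\mathrm{SU}(k)$, shifted up by $\binom{k+1}2$ \cite{Speh,VZ}. So $\cH^*(\tpi_\Sigma)$ is one-dimensional in excess $v_0(2,k)$, and the rest has excess at most $v_0(2,k)-3$.

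\item If $d\ge3$, put $m=\lfloor d/2\rfloor$. Then $\pi_\Sigma$ is a product of $m$ Speh representations of $\GL_{2k}\R$ and, for odd $d$, a character of $\GL_k\R$, all with the same center. Omitting the factor $\C[\log\nu]$ raises the top excess by $1$. So by Lemma~\ref{lem:induced}, the top excess of $\tpi_\Sigma$ is at most $m(v_0(2,k)+1)-m(m-1)k^2-1$, plus $2k-mk^2$ if $d$ is odd. This equals $v_0(d,k)$.
\end{itemize}

Some of these classes cancel in $\A(\Sigma)$. For a segment with $l$ factors and $1\le p<l$, let $\B_{p,l}$ be the submodule of $\A(\Sigma)$ in which every link is joined except the $p$th from the top. Let $\pi=\pi_\Sigma$, and let $\pi'$ and $\pi''$ be the discrete representations of the top $p$ and the bottom $l-p$ factors. Then \eqref{eq:ses} becomes
\begin{equation}\label{eq:B}
0\longrightarrow\tpi\longrightarrow\B_{p,l}\longrightarrow\tpi'\times\tpi''\longrightarrow0 .
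\end{equation}

\begin{lemma}\label{lem:B}
\begin{enumerate}
\item[(a)] Let $d=1$ with sign $+$. If $l$ is even, then $\cH^*(\B_{1,l})=0$. If $l$ is odd, then $\cH^*(\B_{1,l})$ is one-dimensional in excess $0$, and the rest has excess at most $-5$.
\item[(b)] Let $d=1$ with sign $-$. Then $\cH^r(\B_{2,l})=0$ for $r>-2$.
\item[(c)] Let $d=2$. Then $\cH^r(\B_{1,l})=0$ for $r>v_0(2,l)-3$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first identify the connecting map $\partial$ of \eqref{eq:B}. Twist so that $s(\Sigma)=0$, pass to vectors fixed by the positive scalars, and write $\HH^*$ for $(\mathfrak{sl}_{dl},\OO(dl))$-cohomology. The module $Y=\pi'\times\pi''$ lies in a family of twists with one parameter $z$. The Eisenstein series of this family has a simple pole at $0$, with residues in $\pi$. Taking the residue of the Eisenstein series of a Laurent section therefore maps the sequence
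\[
0\longrightarrow Y\longrightarrow Y(\!(z)\!)/zY[\![z]\!]\longrightarrow Y(\!(z)\!)/Y[\![z]\!]\longrightarrow0
\]
to \eqref{eq:B}. The map is a surjection $Y\to\pi$ on the left, and by (E2) it is an isomorphism on the right.

The computation in Lemma~\ref{lem:induced} gives $\HH^*(Y\otimes F^*)=H\oplus H\alpha$. Here $H$ is the cohomology of the right-hand term, and $\alpha$ is the degree-one class of the split center of the Levi subgroup. The connecting map of the displayed sequence takes $H$ isomorphically onto $H\alpha$. Multiplication by $\alpha$ is the connecting map of the first-order deformation of $Y$, so it is self-adjoint up to sign under Poincar\'e duality. It follows that the transpose of $\partial$ is the map
\begin{equation}\label{eq:transpose}
\HH^*(\pi^\vee\otimes F')\longrightarrow\HH^*(Y^\vee\otimes F')/(\alpha),\qquad F'=F\otimes(\operatorname{sgn}\det)^{dl+1},
\end{equation}
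induced by the inclusion $\pi^\vee\subset Y^\vee$.

If $d=1$, this is the inclusion of the constants into the functions on a Grassmannian. So \eqref{eq:transpose} is restriction of invariant forms from $\mathfrak{sl}_l$ to $\mathfrak{sl}_p\oplus\mathfrak{sl}_{l-p}$. The forms $x_{4j+1}$ restrict additively and the Euler class restricts multiplicatively. Hence \eqref{eq:transpose} is onto in cases (a) and (b), and $\cH^*(\B_{p,l})$ is dual to its kernel. In (a), the kernel is zero for even $l$, and is the ideal generated by $x_{2l-1}$ for odd $l$. In (b), it is zero for odd $l$. For even $l\ge4$ it is generated by $x_{2l-3}$ times the Euler class, which gives excess at most $2-l$.

Now let $d=2$, let $w$ be the weight, and put $R=\binom{l+1}2$. Consider the weights of the diagonal circle in $\mathrm{SO}(2)^l$. The module $Y^\vee$ embeds in a product of $l$ twists of $D_w$. By Frobenius reciprocity, each of its $\OO(2l)$-types has a weight at least $l(w+1)$. Up to twist, $F'$ has highest weight $((w-l)^l,0^l)$, so its weights have absolute value at most $l(w-l)$. The weights of $\mathfrak{sl}_{2l}/\mathfrak{so}_{2l}$ are $0$ and $\pm2$. So a nonzero $q$-cochain with values in $Y^\vee\otimes F'$ requires $2q+l(w-l)\ge l(w+1)$, that is, $q\ge R$.

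Thus degree $R$ contains no nonzero coboundaries or multiples of $\alpha$, and \eqref{eq:transpose} is injective in that degree. This says that $\partial$ maps the line $\cH^{v_0-1}(\tpi'\times\tpi'')$ onto the line $\cH^{v_0}(\tpi)$, where $v_0=v_0(2,l)$. By \eqref{eq:v0}, all other classes of these two modules have excess at most $v_0-3$.
\end{proof}

Let $\cN=\{0,3,5,6,7,8,\dots\}$ be the additive monoid generated by the odd numbers greater than $1$.

\begin{proposition}\label{prop:segment}
Let $\Sigma$ be a segment of type $(d,k)$.
\begin{enumerate}
\item[(a)] Let $d=1$ with sign $+$, and let $r\ge0$. Then $\cH^r(\A(\Sigma))\ne0$ if and only if $r\le1$ and $k-r\in\cN$.
\item[(b)] Let $d=1$ with sign $-$, and let $r\ge0$. Then $\cH^r(\A(\Sigma))\ne0$ if and only if $r=1$ and $k=2$.
\item[(c)] If $d\ge2$, then $\cH^r(\A(\Sigma))=0$ for $r>v_0(d,k)$. If $d=2$ and $k\ge2$, this holds for $r>v_0(2,k)-3$.
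\end{enumerate}
\end{proposition}

\begin{proof}
Write $\A_j$ for the module of a subsegment with $j$ factors. Fix $p<k$ and join the first $p-1$ links. Using \eqref{eq:ses}, filter the result according to the first cut link after the $p$th. By Proposition~\ref{prop:factor}, the quotients are
\begin{equation}\label{eq:quot}
\B_{p,l}\times\A_{k-l}\qquad(p<l\le k).
\end{equation}
When $d=1$, these products involve no inversions, and all their factors have the same sign.

(a) The cohomology of $\A_1$ is a line in excess $1$. Iterating \eqref{eq:quot} with $p=1$ filters $\A_k$ by products of modules $\B_{1,l}$, possibly followed by one factor $\A_1$. Let $N(k)$ be the number of compositions of $k$ into odd parts greater than $1$, with $N(0)=1$. By Lemma~\ref{lem:B}(a), the quotients contribute $N(k)$ classes in excess $0$ and $N(k-1)$ classes in excess $1$, and everything else has excess at most $-4$. So the dimensions $a_r(k)=\dim\cH^r(\A_k)$ vanish for $r>1$ and satisfy
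\[
a_0(k)-a_1(k)=N(k)-N(k-1).
\]
For $k\ge2$, filter in the same way the submodule in which the last link is joined. Its quotients are products of modules $\B_{1,l}$, possibly followed by $\tpi_\Delta$ with $\Delta$ of length $2$. The cohomology of this last factor is a line in excess $3$. So the submodule has no cohomology in excess $1$ or $2$. The quotient by it is $\A_{k-1}\times\A_1$, whence $a_1(k)=a_0(k-1)$. Induction gives $a_r(k)=N(k-r)$ for $r=0,1$.

(b) Now $\A_1$ has no cohomology, so we may join the first link. For $k=2$ this leaves $\tpi_\Sigma$, whose cohomology is a line in excess $1$. For $k>2$, use \eqref{eq:quot} with $p=2$. By Lemma~\ref{lem:B}(b) and induction, every class has excess at most $-2+1$.

(c) The module $\A(\Sigma)$ is filtered by products of modules $\tpi_\Delta$, so the first claim follows from \eqref{eq:v0}. The second follows from the first, \eqref{eq:v0}, Lemma~\ref{lem:B}(c), and \eqref{eq:quot} with $p=1$.
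\end{proof}

\subsection{Arbitrary supports}\label{sec:inequality}

From now on we identify each maximal segment of $\phi$ with its parameter, a subset of $A$. We call it a \emph{run} if it has rank $1$, and a \emph{block} otherwise. A run is a set of consecutive numbers, and two runs are never adjacent. A run is \emph{covered} if it lies in the convex hull of some block, and \emph{exposed} otherwise. The weight $\lambda$ is constant along a run, and we call this constant the \emph{value} of the run.

Let $c(\rho)$ be the number of obstructed links of a run $\rho$. By Remark~\ref{rem:obstruct}, a block that obstructs such a link has half of its elements on each side of $\rho$. So $c(\rho)=0$ for exposed runs.

\begin{proposition}\label{prop:degree}
If $\cH^r(\A(\phi);V_\lambda)\ne0$, then
\begin{equation}\label{eq:degree}
r\le\sum_\Sigma v(\Sigma)-\sum_{\{\Sigma,\Sigma'\}}\iota(\Sigma,\Sigma').
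\end{equation}
The sums are over maximal segments and unordered pairs of them, and $v$ is as follows.
\begin{itemize}
\item A block of type $(2,k)$ with an unobstructed link has $v=v_0(2,k)-3$. Any other block of type $(d,k)$ has $v=v_0(d,k)$.
\item A covered run has $v(\rho)=1+2c(\rho)$.
\item For an exposed run, $v(\rho)$ is some integer with $\cH^{v(\rho)}(\A(\rho))\ne0$. The sign here is $+$ exactly when the value of $\rho$ is congruent to $n-1$ modulo $2$.
\end{itemize}
\end{proposition}

\begin{proof}
By \eqref{eq:ses}, we can divide the obstructed links into sets $J$ and $T_0$ so that $\cH^r(\A(\phi;J,T_0))\ne0$. Apply Proposition~\ref{prop:factor} and Lemma~\ref{lem:induced} to this module.

In each resulting factor we remove the joined links one at a time. By \eqref{eq:ses}, if $\cH^{r'}(\A(\Sigma;J'\cup\{e\},T'))$ is nonzero, then so is $\cH^{r'}(\A(\Sigma;J',T'))$ or $\cH^{r'-1}(\A(\Sigma;J',T'\cup\{e\}))$. Once no joined links remain, we factor again. We obtain a set $T$ of obstructed links that cuts $\phi$ into segments $\Delta_j$, together with integers $r_j$, such that $\cH^{r_j}(\A(\Delta_j))\ne0$ and
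\[
r\le|T|+\sum_jr_j-\sum_{j<l}\iota(\Delta_j,\Delta_l).
\]

Now group the terms by maximal segment, using the additivity of $\iota$. For a block, Proposition~\ref{prop:segment}(c) and \eqref{eq:v0} give the bound $v$; note that an unobstructed link leaves some $\Delta_j$ with at least two factors. A run that is cut $m\le c(\rho)$ times contributes at most $m+(m+1)$. An exposed run is not cut, and Lemma~\ref{lem:induced} gives its sign.
\end{proof}

\section{The vanishing theorems}\label{sec:vanishing}

We state the combinatorial estimate in \S\ref{sec:statement}. We then prove Theorem~\ref{thm:B} in \S\ref{sec:proofB} and Theorem~\ref{thm:A} in \S\ref{sec:proofA}.

\subsection{Clusters}\label{sec:statement}

Translate $A$ into $\Z$. A \emph{hole} is an integer in the convex hull of $A$ that is not in $A$, and a \emph{gap} is a maximal string of consecutive holes. The lengths of the gaps are the nonzero numbers $\lambda_j-\lambda_{j+1}$. For $y\in A$, write $\lambda(y)$ for the corresponding entry of $\lambda$.

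A \emph{cluster} $C$ is the part of $A$ lying in one connected component of the union of the convex hulls of the blocks. Let $r(C)$ be the sum of the terms of \eqref{eq:degree} that involve only segments in $C$. Then \eqref{eq:degree} reads
\begin{equation}\label{eq:sum}
r\le\sum_{\text{clusters}}r(C)+\sum_{\text{exposed runs}}v(\rho).
\end{equation}
Let $\|C\|$ and $\psi(C)$ be the invariants of the weight $(\lambda(y))_{y\in C}$, and let $g(C)$ be the number of holes in the hull of $C$.

\begin{proposition}\label{prop:cluster}
Every cluster $C$ has the following properties.
\begin{enumerate}
\item[(a)] $r(C)\le\psi(C)-1$.
\item[(b)] $\|C\|\ge2r(C)+4$.
\item[(c)] If $r(C)\ge1$, then $g(C)\ge2r(C)$ and $\|C\|\ge r(C)^2-r(C)+6$.
\item[(d)] Either $|C|>r(C)$, or $C$ is a single block of type $(2,1)$ or $(3,1)$.
\end{enumerate}
\end{proposition}

We prove this in \S\ref{sec:clusters}.

\subsection{The proof of Theorem B}\label{sec:proofB}

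Suppose that the cohomology in codimension $i$ is nonzero. By \eqref{eq:franke}, the inequality \eqref{eq:sum} holds with $r=n-i$ for some support. Each exposed run has $v\le1$. Consecutive exposed runs are separated by a cluster or by a gap lying outside all clusters. So Proposition~\ref{prop:cluster}(a) gives
\[
n-i\le1+\#\{\text{gaps outside clusters}\}+\sum_C\psi(C)\le1+\psi(\lambda),
\]
which proves the vanishing.

For the converse, choose integers $x_0>\dots>x_s$ with the prescribed differences. Form $\lambda$ from one copy of each even $x_j$ and two copies of each odd $x_j$. These entries will be the runs. For each difference $21$, add two further copies of both of its ends, next to the gap. The four new elements of $A$ have the form $a+1,\,a,\,a-22,\,a-23$. Put twists of the two distinct eigenforms of classical weight $24$ on $\{a+1,a-22\}$ and $\{a,a-23\}$. Finally, add $n-1$ to every entry of $\lambda$.

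The resulting support has no obstructed links, so $\A(\phi)$ factors by Proposition~\ref{prop:factor}. Each run has cohomology in excess $1$, and each pair of eigenforms contributes $2+2-1=3$. By Lemma~\ref{lem:induced}, there is cohomology in excess $1+\psi(\lambda)$. \qed

\subsection{The proof of Theorem A}\label{sec:proofA}
\setcounter{step}{0}

Put $r=n-i\ge2$ and $u=n-4i$. Define $f_0(y)=y(y-1)$, $f_1(y)=y(y+2)$, and
\[
\epsilon(u)=\min\big(\{f_1(u)\}\cup\{f_0(u+3e):e\in\cN\}\big).
\]
For $u\ge0$ we have $\epsilon(u)=u(u-1)$. For $u=-1,-2,\dots,-12$ the values are
\[
-1,\ 0,\ 3,\ 8,\ 12,\ 6,\ 2,\ 0,\ 0,\ 2,\ 6,\ 6 .
\]
For $u\le-13$ the value is $2$ if $u\equiv2\pmod 3$, and $0$ otherwise. Since $r\equiv u\pmod 3$, the definition of $\mu$ amounts to
\begin{equation}\label{eq:mu}
3\mu(n,i)=2r(r-1)+\epsilon(u).
\end{equation}

Given $\eta\in\{0,1\}$, call an integer $x\ge0$ \emph{single} if $x\equiv\eta\pmod2$, and \emph{double} otherwise. Put $m(x)=1$ or $2$ accordingly. For a finite set $X$ of such integers, let $\len X=\sum m(x)$ and $\wt X=\sum m(x)x$. If $X$ has $a$ single and $b$ double elements, the least possible value of $\wt X$ is $a(a-1)+2b^2$ for $\eta=0$, and $a^2+2b(b-1)$ for $\eta=1$. When $|X|=r$ and $\len X=n-e$, we have $b=i-e$ and $a=r-b$, and this bound becomes
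\begin{equation}\label{eq:wt}
3\wt X\ge2r(r-1)+f_\eta(u+3e).
\end{equation}

\begin{step}
Some $\lambda$ with $\|\lambda\|=\mu(n,i)$ has nonzero cohomology in codimension $i$.
\end{step}

Take $(\eta,e)=(0,0)$ if $u\ge0$, and $(\eta,e)=(1,0)$ if $-4\le u\le-1$. If $u\le-5$, take $\eta=0$ and an $e\in\cN$ attaining $\epsilon(u)$; then $-2\le u+3e\le4$. With $y=u+3e$, we have $f_\eta(y)=\epsilon(u)$ in each case. The integers $a=(2r+y)/3$ and $b=(r-y)/3$ are nonnegative. Moreover $a\ge1$ if $\eta=0$, and $b\ge1$ if $\eta=1$.

Let $X$ consist of the $a$ smallest single and the $b$ smallest double integers, so $0\in X$. Form $\lambda$ from $m(x)$ copies of each $x\in X$ and $e$ further zeros, and add $n-1-\eta$ to every entry. This weight has $n$ entries, and $\|\lambda\|=\wt X=\mu(n,i)$. The support consisting of characters has $r$ runs and no obstructed links. By Proposition~\ref{prop:segment}, each run has cohomology in excess $1$. So $\cH^r(\A(\phi);V_\lambda)\ne0$ by Proposition~\ref{prop:factor} and Lemma~\ref{lem:induced}.

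\medskip
For the remaining steps, let $\lambda$ be any weight with nonzero cohomology in codimension $i$, and fix a support for which \eqref{eq:sum} holds. Let $\eta\equiv n-1-\lambda_n\pmod 2$, and measure all values relative to $\lambda_n$. An exposed run then has sign $+$ exactly when its value is single.

\begin{step}
There is a set $X$ with $|X|\ge r$, $\len X\le n$, and $\wt X\le\|\lambda\|$. If some term of \eqref{eq:sum} is negative, then $|X|>r$. If some cluster has $r(C)\ge0$, then $\wt X\le\|\lambda\|-4$.
\end{step}

Put into $X$ the value $x$ of each exposed run with $v=1$. By Proposition~\ref{prop:segment}, this run has at least $m(x)$ elements.

Next, let $C$ be a cluster with $p=r(C)\ge1$ and least value $x_0$. We put into $X$ a set of $p$ integers above $x_0$, chosen as follows.
\begin{itemize}
\item Suppose that $|C|>p$. Take the first $p-1$ single integers and the first double integer above $x_0$, except when $p\le2$ and $x_0+1$ is single, in which case take the first $p$ single integers. The chosen integers satisfy $x-x_0<2p$ and $\sum m(x)(x-x_0)\le p^2-p+2$.
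\item Otherwise $C$ is a block of type $(2,1)$ or $(3,1)$, and $p=|C|$. By (W1) and (W2), we have $g(C)\ge10$, and $\|C\|\ge10$ or $\|C\|\ge30$ respectively. Take the first $p$ single integers above $x_0$.
\end{itemize}
In both cases, using Proposition~\ref{prop:cluster}(c) in the first, the chosen integers lie strictly between the extreme values of $C$. They contribute at most $|C|$ to $\len X$, and at most $|C|x_0+\|C\|-4$ to $\wt X$. A cluster with $r(C)=0$ contributes nothing to $X$, and has $\|C\|\ge4$ by Proposition~\ref{prop:cluster}(b). This proves the claims about $\len X$ and $\wt X$.

The only possible repetitions among the chosen integers come from exposed runs with equal values. Two such runs are separated by a cluster with $\|C\|=0$, and Proposition~\ref{prop:cluster}(b) gives $r(C)\le-2$ for it. So each repetition is outweighed by its own negative term in \eqref{eq:sum}. This proves the claims about $|X|$.

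\begin{step}
We have $\|\lambda\|\ge\mu(n,i)$.
\end{step}

Let $X_0$ consist of $r$ elements of $X$ with the smallest values of $m(x)x$, and put $e=n-\len X_0\ge0$. If $u\ge-2$, then $f_\eta(u+3e)\ge\epsilon(u)$, and we are done by \eqref{eq:mu} and \eqref{eq:wt}.

Let $u\le-3$. We always have $f_\eta(u+3e)+12\ge\epsilon(u)$. Indeed $\epsilon(u)\le12$, and the only negative value $f_1(-1)=-1$ requires $u\equiv2\pmod3$, in which case $\epsilon(u)\le8$. So we are done whenever $\|\lambda\|\ge\wt X_0+4$. In particular we may assume that every cluster has $r(C)<0$.

Suppose that $X\ne X_0$. Only three integers have $m(x)x<4$, so if $r\ge3$ then $\wt X\ge\wt X_0+4$. If $r=2$, then $|X|\ge3$ and $\wt X\ge4\ge\mu(n,i)$. Either way we are done.

So suppose that $X=X_0$. By Step 2 there are no clusters, every run has $v\in\{0,1\}$, and the runs have distinct values. By Proposition~\ref{prop:segment}, each run with a double value has length $2$ and $v=1$. Hence $e$ is the sum of $|\rho|-v(\rho)$ over the runs with single values, and $e\in\cN$. If $\eta=0$ or $e=0$, then $f_\eta(u+3e)\ge\epsilon(u)$ by definition.

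Otherwise $\eta=1$ and $e\ge3$. All single values are then positive, so $\|\lambda\|\ge\wt X+e$, and only the case $e=3$ remains. It requires $9+f_1(u+9)\ge\epsilon(u)$. The left side is at least $8$, which suffices unless $u=-5$, and for $u=-5$ it equals $33$. This completes the proof of Theorem~\ref{thm:A}. \qed

\section{Estimates for clusters}\label{sec:clusters}

It remains to prove Proposition~\ref{prop:cluster}. Fix a cluster $C$. The idea is that every block has a long hull, and an integer in that hull either belongs to another segment, which lowers $r(C)$, or is a hole, which makes the weight larger. In \S\ref{sec:share} we divide $r(C)$ among the blocks. In \S\ref{sec:tokens} we compare the share of each block with the holes in its hull, and in \S\ref{sec:finish} we add up.

\subsection{The share of a block}\label{sec:share}

For a block $B$ and an integer $x\notin B$, let $\omega_B(x)$ be the smaller of the numbers of elements of $B$ above and below $x$. Put $\Omega=\sum_B\omega_B$. These functions are constant on runs. For a run $\rho$, another block $B'$, and a hole $x$, the definitions give
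\begin{equation}\label{eq:omega}
\iota(B,\rho)=|\rho|\,\omega_B(\rho),\qquad\iota(B,B')\ge\sum_{y\in B'}\omega_B(y),\qquad\iota(B,B')\ge\omega_B(x)\,\omega_{B'}(x).
\end{equation}

\paragraph{Splitting some blocks in half.}
Suppose that a run has $c(\rho)>0$ and $\Omega(\rho)=1$. Then $c(\rho)=1$. The obstructing block is $B=\{y\pm\frac w2\}$ with $w\ge17$, and the obstructed link is $\{y\pm\frac12\}$. Replace $B$ by the two \emph{halves} $\{y-\frac w2,y-\frac12\}$ and $\{y+\frac12,y+\frac w2\}$, each with $v=\frac32$. Replace $\rho$ by its at most two remaining parts, each with $c=0$ and $v=1$.

Before this change, $B$ and $\rho$ contributed $2+3-|\rho|$ to $r(C)$. Their replacements contribute at least $3-(|\rho|-2)$, which is the same. Every other segment lies on one side of $\rho$, so its total $\iota$ with these sets is unchanged. We make this change wherever possible, and count halves as blocks with $k=1$. From now on, $c(\rho)>0$ implies $\Omega(\rho)\ge2$.

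\paragraph{Shares.}
Assign each obstructed link of a run to one block that obstructs it. Let $c_B(\rho)$ be the number of links of $\rho$ assigned to $B$, and put $c(B)=\sum_\rho c_B(\rho)$. Each factor obstructs at most one such link, so $c(B)\le k$ for $B$ of type $(d,k)$.

Call a run \emph{free} if $|\rho|\,\Omega(\rho)=1$. The terms of $r(C)$ involving a run add up to $1+2c(\rho)-|\rho|\,\Omega(\rho)$. This is zero for a free run. For any other run we have $1+c(\rho)\le\frac12|\rho|\,\Omega(\rho)$, so the sum is at most $c(\rho)-\frac12|\rho|\,\Omega(\rho)$. Define
\[
I(B)=\sum_{B'\ne B}\iota(B,B'),\qquad q(B)=\sum_{\rho\text{ not free}}\big(|\rho|\,\omega_B(\rho)-2c_B(\rho)\big),
\]
where $B'$ ranges over blocks. Each term of $q(B)$ is nonnegative, since $c_B(\rho)>0$ forces $|\rho|\ge2$ and $\omega_B(\rho)\ge k$. We conclude that
\begin{equation}\label{eq:share}
r(C)\le\sum_Bt(B),\qquad\text{where }\ t(B)=v(B)-\tfrac12I(B)-\tfrac12q(B)\in\tfrac12\Z .
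\end{equation}
Call $B$ \emph{alone} if it is the only block of $C$. If $B$ is neither alone nor a half, then $I(B)\ge k$.

\subsection{Counting holes}\label{sec:tokens}

On each hole $x$ place $\min(\omega_B(x),2)$ \emph{tokens} belonging to $B$. Double this number if $\{x+1\}$ is a free run; in that case $\Omega(x)=1$. Let $E(B)$ be the number of tokens of $B$, and let $E^*(B)$ be the number of those that lie on the top four holes of some gap. Put
\[
h(B)=\max(2,1+I(B))\ \text{ if }k=1,\qquad h(B)=2+\lfloor I(B)/2\rfloor\ \text{ if }k\ge2 .
\]
By \eqref{eq:omega}, a hole in the hull of $B$ carries at most $h(B)$ tokens in total. Therefore
\begin{equation}\label{eq:load}
\sum_B\frac{\#\{\text{tokens of $B$ on }x\}}{h(B)}\le1\qquad\text{for every hole }x .
\end{equation}

A \emph{chamber} of $B$ is the set of integers strictly between two successive elements of $B$. The \emph{capacity} of a chamber with $L$ integers is $\lfloor9L/10\rfloor$ if $\omega_B=1$ on it, and $2L$ otherwise. Let $\Lambda(B)$ be the total capacity minus $2c(B)$, and put $\kappa(B)=\Lambda(B)-2v(B)$. We now drop $B$ from the notation.

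\begin{lemma}\label{lem:capacity}
The number of tokens of $B$ in any set of chambers is at least their capacity minus $I+q+2c$. In particular, $E\ge\kappa+2t$.
\end{lemma}

\begin{proof}
By \eqref{eq:omega}, the sum of $\omega_B$ over the elements of other blocks and of non-free runs is at most $I+q+2c$. Every other integer in a chamber is a hole or a free run, and free runs occur only where $\omega_B=1$. A free run directly above a hole accounts for one extra token. Call the other free runs exceptional.

If $y<y'$ are exceptional and lie in the same chamber, then $y'-1$ belongs to another block. The hull of that block contains neither $y$ nor $y'$, and it contains at least $9$ integers. So $y'-y\ge10$, and a chamber has at most $\lceil L/10\rceil$ exceptional runs. Since $L-\lceil L/10\rceil=\lfloor9L/10\rfloor$, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:table}
Halves have $\kappa\ge3$, and all other blocks have $\kappa\ge4$. Every block with $t\ge0$ satisfies the bounds in one row of the following table.
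\[
\begin{array}{cl|c|c|c|c}
&\text{block}&2t\le&\kappa\ge&2t(h-1)\le&th\le\\\hline
1&\text{half}&3-I&3&3&3\\
2&\text{type }(2,1)&4-I&5&4&3\ (4\text{ if alone})\\
3&k=1,\ d\ge3&6-I&10&9&6\\
4&\text{type }(3,2)&8-I&28&12&9\\
5&k\ge2&6-I&10&8&6\\
6&k=2,\ I\ge6&8-I&10&8&5\\
7&k=4&2-I&8&2&2
\end{array}
\]
\end{lemma}

\begin{proof}
The last two columns follow from the bound on $2t$ and the definition of $h$. We check the other two.

If $c>0$, then either $\omega_B\ge2$ on a middle chamber with more than $c$ integers, or $B$ has type $(2,1)$ and $w\ge17$. So $\Lambda\ge0$ always, which disposes of the blocks with $v_0\le-3$. The remaining types are as follows:
\[
\begin{array}{l|l}
(2,k),\ k=1,\dots,7&v_0=2,4,5,5,4,2,-1\\
(d,1),\ d=3,\dots,8&v_0=3,3,3,2,1,-1\\
(3,2),\ (3,3),\ (4,2)&v_0=4,2,1.
\end{array}
\]
The hull of a block of type $(d,k)$ and weight $w$ contains $w+k$ integers. We bound $w$ by (W1), (W2) and Remark~\ref{rem:obstruct}.

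A half has $L\ge7$, so $\Lambda\ge6$. Type $(2,1)$ has $L\ge10$, and $L\ge16$ if $c=1$, so $\Lambda\ge9$. This gives rows 1 and 2.

Type $(3,1)$ has $\Lambda\ge18$. For type $(d,1)$ with $d\ge4$, the capacity of the inner chambers minus $2c$ is at least their number of integers. According as the two outer chambers have $L\ge10$ or $L<10$, we get $\Lambda\ge18$ or $\Lambda\ge w-1-d$. For $(w_1,w_2)=(19,7)$ a direct count gives $\Lambda\ge18$. So $\kappa\ge10$ for $3\le d\le8$, which gives row 3.

The types $(3,2)$, $(3,3)$, $(4,2)$ have $\Lambda\ge36$, $32$, $22$ respectively. They fall in rows 4 and 5.

Finally, consider type $(2,k)$ with $2\le k\le7$. We have $\Lambda\ge22-2k$ if $c=0$. We have $\Lambda\ge34-4k$ if $w\ge17$, and this holds whenever $c>0$. Hence $\kappa\ge10,6,4,4,6,8$ for $k=2,\dots,7$. If some link of $B$ is unobstructed, then $v\le2$ and these bounds increase by $6$, so we are in row 5.

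Suppose instead that all $k-1$ links are obstructed and that $t\ge0$. Choose an obstructing factor for each link. These factors are distinct, and each has rank $1$ or at least $3$. One of rank at least $3$ contributes at least $3k$ to $I$, by Lemma~\ref{lem:nested}. A run $\rho$ in the hull of $B$ contributes at least $k|\rho|-2(|\rho|-1)$ to $q$.
\begin{itemize}
\item Suppose that some chosen factor has rank at least $3$. If $k\ge4$, then $I\ge12$. If $k=3$, the second factor makes $I+q\ge12$. Both contradict $t\ge0$. So $k=2$, and we are in row 6.
\item Suppose that all chosen factors have rank $1$. They lie in one run, so $q\ge(k-1)(k-2)+2$, which forces $k\le4$. Also $w\ge17$, so $\kappa\ge18,12,8$ for $k=2,3,4$. We are in row 5 if $k\le3$, and in row 7 if $k=4$.\qedhere
\end{itemize}
\end{proof}

\begin{lemma}\label{lem:tokens}
Let $B$ be a block with $t\ge0$.
\begin{enumerate}
\item[(a)] $E\ge2th$.
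\item[(b)] If $B$ is not alone, then $E\ge t(th+\frac12)$.
\item[(c)] $E^*>th$, unless $B$ is alone, has type $(2,1)$, and has a gap of length greater than $4$ in its hull.
\end{enumerate}
\end{lemma}

\begin{proof}
Lemmas~\ref{lem:capacity} and~\ref{lem:table} give $E\ge\max(2th,3)$ in row 1, and $E\ge2th+1$ in the other rows. This proves (a). It also proves (b) in row 1, where $t\le\frac32$, and in the other rows when $t\le2$.

If $t>2$ and $B$ is not alone, there are two cases. In row 3 we have $I=1$ and $t=\frac52$, so $t(th+\frac12)<15\le E$. In row 4 we have $I\ge2$ and $t\le3$, so $t(th+\frac12)<29\le E$. This proves (b).

For (c), call a gap long if its length exceeds $4$. If the hull of $B$ contains no long gap, then $E^*=E>th$. So suppose that it contains one. A long gap contributes at least $4$ to $E^*$, and at least $8$ if $\omega_B\ge2$ on it. This settles rows 1, 2, 5, 6 and 7.

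In row 4, Lemma~\ref{lem:capacity} gives at least $18-8$ tokens in each of the two chambers, so $E^*\ge16$. In row 3 we are done unless there is exactly one long gap and it lies in an outer chamber. By symmetry, the capacity of the other chambers minus $2c$ is at least $\Lambda/2\ge5+v$. They therefore contain at least $5+v-(2v-2t)\ge2+2t$ tokens. So $E^*\ge6+2t>th$.
\end{proof}

\subsection{The proof of Proposition~\ref{prop:cluster}}\label{sec:finish}

Write $r=r(C)$, which is an integer.

\paragraph{Part (a).}
In the exceptional case of Lemma~\ref{lem:tokens}(c), we have $r\le2<4\le\psi(C)$. Otherwise every block satisfies $t<E^*/h$, including those with $t<0$. Summing \eqref{eq:load} over the top four holes of each gap gives $r<\sum_BE^*/h\le\psi(C)$.

\paragraph{Part (b).}
Number the holes in the hull of $C$ from the bottom, and let $\ell(y)$ be the number of them below $y$. Then $\|C\|=\sum_{y\in C}\ell(y)$. Let $W(B)$ be the sum of $\ell$ over $B$ and over the free runs in its hull. Each free run lies in the hull of just one block, so $\|C\|\ge\sum_BW(B)$. The number of tokens of $B$ on a hole is at most the number of these elements above that hole. Hence
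\begin{equation}\label{eq:W}
W(B)\ge|B|\,\ell(\min B)+E(B).
\end{equation}
Lemma~\ref{lem:capacity} and \eqref{eq:share} now give
\begin{equation}\label{eq:linear}
\|C\|\ge2r+\sum_B\kappa(B).
\end{equation}
Since halves come in pairs, $\sum\kappa\ge4$ by Lemma~\ref{lem:table}.

\paragraph{Part (c).}
For each block with $t>0$, give mass $1/(2h)$ to each of its lowest $2th$ tokens. These exist by Lemma~\ref{lem:tokens}(a). The total mass is at least $r$, and by \eqref{eq:load} each hole carries mass at most $\frac12$. So $g(C)\ge2r$.

For $r\le2$, the bound on $\|C\|$ follows from (b). For $r=3$ it follows from \eqref{eq:linear}, since $\sum\kappa\ge6$: either there are at least two blocks, or the only block has $t\ge3$ and hence $\kappa\ge10$. If $r\ge4$ and there is only one block, then it lies in row 4 and $r=4$, and \eqref{eq:linear} suffices again.

So suppose that $r\ge4$ and that no block is alone. Every hole in the hull of $B$ carries a token of $B$, so the $j$th token of $B$ lies on a hole with number at most $\ell(\min B)+j$. Weight each mass by the number of its hole. The contribution of $B$ is then at most
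\[
t\,\ell(\min B)+t(th+\tfrac12)\le W(B),
\]
by \eqref{eq:W}, Lemma~\ref{lem:tokens}(b), and $t\le|B|$. The weighted total is smallest when the mass fills the lowest holes. Therefore
\[
\|C\|\ge\tfrac12(1+2+\dots+2r)=r^2+\tfrac r2\ge r^2-r+6 .
\]

\paragraph{Part (d).}
Every block has $v(B)\le|B|$. Equality holds only for the types $(2,1)$ and $(3,1)$, and for type $(2,2)$ with its link obstructed. If $r\ge|C|$, then \eqref{eq:share} shows that $C$ contains no runs and no halves, and that every block has $I=0$ and $v(B)=|B|$. So $C$ is a single block. It cannot have type $(2,2)$, since the obstructing factor would also lie in $C$. This completes the proof of Proposition~\ref{prop:cluster}. \qed

\end{document}
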